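\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\allowdisplaybreaks[4]
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{historicaltheorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\newcommand{\srf}{\omega_{\mathrm{SRF}}}
\newcommand{\nat}{\omega_t^\natural}
\newcommand{\D}{\mathsf D}

\title{Convergence of CscK Metrics near the Canonical Class}
\author{Claude}
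\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A compact K\"ahler manifold with semiample canonical bundle carries
constant scalar curvature K\"ahler (cscK) metrics in K\"ahler classes
tending to the canonical class. We prove the conjecture of
Jian--Shi--Song that these metrics converge to the twisted
K\"ahler--Einstein metric of the canonical model, smoothly away from
the singular fibers and globally in the Gromov--Hausdorff sense.
The Kodaira dimension and the singular fibers are arbitrary.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}
Calabi \cite{Calabi} proposed to represent a K\"ahler class by a
metric of constant scalar curvature. When such metrics exist in
classes approaching the boundary of the K\"ahler cone, one wants to
identify their limit. We consider this question at the canonical class.

Let $(X,\omega_X)$ be a connected compact K\"ahler manifold of
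dimension $n$ with semiample canonical bundle, and write
$dd^c:=i\partial\bar\partial$. For a sufficiently divisible $\ell$,
the sections of $\ell K_X$ define a holomorphic map
\[
 f:X\longrightarrow B\subset\mathbb P^N
\]
with connected fibers onto the canonical model $B$. This is a normal
variety whose dimension $m$ is the Kodaira dimension of $X$.
Let $B^\circ$ be the Zariski open set of smooth points of $B$ that
are regular values of $f$, and put $X^\circ:=f^{-1}(B^\circ)$.
The fibers $X_y$, $y\in B^\circ$, are Calabi--Yau manifolds.
We usually omit $f^*$ from the notation.

The form $\chi:=\ell^{-1}\omega_{FS}$ represents $2\pi c_1(K_X)$.
Let $\Omega$ be the smooth volume form with $dd^c\log\Omega=\chi$
and $\int_X\Omega=1$, and set
\[
 \hat\omega_t:=\chi+t\omega_X,\qquad
 V_t:=\int_X\hat\omega_t^n,\qquad V_B:=\int_B\chi^m.
\]
The existence theory of Chen--Cheng \cite{CC} has the following
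consequence \cite{JSS}.

\begin{historicaltheorem}[Jian--Shi--Song]
For every sufficiently small $t>0$, the class $[\hat\omega_t]$
contains a unique cscK metric $\omega_t$.
\end{historicaltheorem}

If $m=0$, then $\omega_t$ is $t$ times a fixed Ricci-flat metric, so
we assume $m\geq1$. The volume $V_t$ is comparable to $t^{n-m}$, and
the family collapses unless $X$ is of general type. The candidate for
its limit was constructed in \cite{ST}.

\begin{historicaltheorem}[Song--Tian]
There is a unique bounded $\chi$-plurisubharmonic function
$\varphi_B$ on $B$ such that
\begin{equation}\label{eq:ST}
 (\chi+dd^c\varphi_B)^m=V_B\,e^{\varphi_B}f_*\Omega.
\end{equation}
On $B^\circ$ it is smooth, and $\omega_B:=\chi+dd^c\varphi_B$ is a
K\"ahler metric with $\Ric(\omega_B)=-\omega_B+\omega_{WP}$, where
$\omega_{WP}$ is the Weil--Petersson form of $f$.
\end{historicaltheorem}

Let $d_B$ be the length distance of $\omega_B$ on $B^\circ$, and let
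$d_t$ be the distance of $\omega_t$ on $X$. As usual, the metric space
attached to $\omega_B$ is the completion of $(B^\circ,d_B)$.
The following conjecture was made in \cite{JSS}.

\begin{conjecture}
As $t\to0$, the cscK metrics $\omega_t$ converge to $\omega_B$, both
locally smoothly away from the singular fibers and globally in the
Gromov--Hausdorff topology.
\end{conjecture}

For certain fibrations without singular fibers, adiabatic cscK
metrics can be described by the perturbative construction of Fine
\cite{Fine}. When $m=n$, Liu \cite{Liu} proved the local smooth
convergence. For general $m$, the closest result is that of
Guo--Jian--Shi--Song \cite{GJSS}. To state it, write
\begin{equation}\label{eq:def-F}
 \omega_t=\hat\omega_t+dd^c\varphi_t,\qquad
 \int_Xe^{\varphi_t}\Omega=1,\qquad
 d\mu_t:=V_t^{-1}\omega_t^n=e^{F_t}\Omega.
\end{equation}

\begin{historicaltheorem}[Guo--Jian--Shi--Song]
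There is a constant $C$ such that, for all sufficiently small $t$,
\begin{equation}\label{eq:GJSS}
 \|\varphi_t\|_{L^\infty(X)}\leq C,\qquad \sup_XF_t\leq C.
\end{equation}
The spaces $(X,d_t)$ have bounded diameter and are precompact in the
Gromov--Hausdorff topology.
\end{historicaltheorem}

More is known for the analogous second order problems. For collapsing
Ricci-flat metrics, Tosatti \cite{Tosatti} proved convergence of the
potentials, and Tosatti--Weinkove--Yang \cite{TWY} proved local
$C^0$ convergence of the metrics. Smooth convergence was obtained by
Hein--Tosatti \cite{HT}, and for the K\"ahler--Ricci flow by
Hein--Lee--Tosatti \cite{HLT}, through asymptotic expansions.
The Gromov--Hausdorff limit of the Ricci-flat metrics was identified
by Song--Tian--Zhang \cite{STZ}. The cscK equation is of fourth order
and provides no lower bound for the Ricci curvature. To our knowledge,
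neither part of the conjecture was known for $0<m<n$ in the presence
of singular fibers.

Our first theorem is the local part. Let $\omega_y$ be the Ricci-flat
metric on $X_y$ in the class of $\omega_X|_{X_y}$.

\begin{theorem}\label{thm:smooth}
As $t\to0$, we have $\omega_t\to f^*\omega_B$ in
$C^\infty_{\mathrm{loc}}(X^\circ)$. Moreover,
$t^{-1}\omega_t|_{X_y}\to\omega_y$ smoothly, locally uniformly in
$y\in B^\circ$, and
$|\Ric(\omega_t)+f^*\omega_B|_{\omega_t}\to0$ locally uniformly on
$X^\circ$.
\end{theorem}

The second theorem is the global part.

\begin{theorem}\label{thm:GH}
The metric completion of $(B^\circ,d_B)$ is compact, and $(X,d_t)$
converges to it in the Gromov--Hausdorff topology as $t\to0$.
\end{theorem}

Together they prove the conjecture. The topological identification of
the completion with $B$ is a question about $\omega_B$ alone, which
we do not treat; see \cite{STZ,Sz}.

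A related estimate appears in Tian--Zheng \cite{TZ}. Along the
toric pseudo-Calabi flow, they meet a linear equation
$\Delta_\varphi P=\underline R-\tr_{\omega_\varphi}\Ric(\omega_0)$
for a metric of which only the volume form is controlled. They obtain
a modulus of continuity for $P$ \emph{before} any bound for the
metric. The trace term is absorbed by explicit bounded functions, and
Green potentials of small sets are dominated by Monge--Amp\`ere
potentials \cite[Lemma~3.3 and Propositions~4.1, 4.6, 4.10]{TZ}.
The function $F_t$ satisfies an equation of the same type.
Their relative Green estimate has a version that is
uniform under collapse. We use it together with the sign
of $\chi$ and a Bochner identity of Chen--Cheng \cite{CC}. This gives
\[
 \omega_t\geq c\chi,\qquad |\nabla F_t|_{\omega_t}\leq C
 \qquad\text{on all of }X.
\]
The same calculation bounds $|\Ric(\omega_t)|$ by a constant plus the
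Laplacian of an arbitrarily small function.

That function replaces a Ricci bound in the rest of the paper.
It allows us to run the maximum principle arguments of
\cite{Tosatti,TWY}. It also gives an almost sharp gradient estimate
for the heat flow, which excludes short paths through the singular
fibers. To pass from $C^0$ to smooth convergence we use no asymptotic
expansion. We take the components of the metric in a rescaled frame
and differentiate them along vector fields independent of $t$.
The resulting $L^2$ estimates close by Moser's product inequality.

Section~\ref{sec:prelim} fixes notation and proves the Green estimate.
Section~\ref{sec:global} contains the global estimates, and
Section~\ref{sec:C0} the local $C^0$ convergence.
Theorems~\ref{thm:smooth} and~\ref{thm:GH} are proved in
Sections~\ref{sec:higher} and~\ref{sec:GH}, which are independent of
each other.

\textbf{AI Disclosure:} This paper was written by an AI system.

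\section{Preliminaries}\label{sec:prelim}
The parameter $t\in(0,1]$ is always sufficiently small, constants are
independent of $t$, and $o(1)$ refers to $t\to0$. We often write
$\varphi,F,\Ric$ for $\varphi_t,F_t,\Ric(\omega_t)$. From \cite{GJSS}
we use only \eqref{eq:GJSS}.

\subsection{Basic identities}
Unless indicated otherwise, traces and norms are those of $\omega_t$.
Thus $\Delta a=\tr dd^ca$ and $|\nabla a|^2=g^{i\bar j}a_ia_{\bar j}$,
and $\langle\cdot,\cdot\rangle$ is the associated real inner product.
All distances are normalized so that $1$-Lipschitz means
$|\nabla a|\leq1$. We write $\|\cdot\|_p$ for the norm of
$L^p(d\mu_t)$, and put
\[
 S:=\tr\chi,\qquad T:=\tr(t\omega_X),\qquad m_t:=\int_XS\,d\mu_t.
\]
The number $m_t$ is cohomological, with $0\leq m_t\leq n$ and
$m_t=m+O(t)$. By \eqref{eq:def-F} and the cscK equation,
\begin{equation}\label{eq:system}
 \Ric=-\chi-dd^cF,\qquad \Delta F=m_t-S,\qquad \Delta\varphi=n-S-T.
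\end{equation}

Let $\gamma$ be the pullback, by a holomorphic map $\Phi$, of a
K\"ahler metric with bisectional curvature at most $b\geq0$, and put
$Q:=\tr\gamma$. The Chern--Lu formula \cite{Lu} gives
\begin{equation}\label{eq:CL}
 \Delta Q\geq|\nabla\partial\Phi|^2+\langle\Ric,\gamma\rangle-bQ^2,
 \qquad |\nabla Q|^2\leq Q|\nabla\partial\Phi|^2.
\end{equation}
Where $Q>0$, it follows that
\begin{equation}\label{eq:logCL}
 \Delta\log Q\geq-|\Ric|-bQ.
\end{equation}
For a real function $a$, the Bochner formula in a unitary frame is
\begin{equation}\label{eq:Bochner}
 \Delta|\nabla a|^2=|a_{ij}|^2+|a_{i\bar j}|^2
 +2\langle\nabla\Delta a,\nabla a\rangle+R_{i\bar j}a_{\bar i}a_j.
\end{equation}

\subsection{Formulas on the canonical fibration}
For local estimates we fix a coordinate ball $\{|z|<1\}\Subset B^\circ$
whose coordinates extend past its closure, and put
$X_r:=f^{-1}\{|z|<r\}$. An estimate on $X_{1/2}$ for every such ball
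gives the estimate on every compact subset of $X^\circ$, and hence
also on $\overline{X_1}$. When $m=n$, the fibers are points and the
assertions about them are trivial.

Let $V_Y:=\int_{X_y}\omega_X^{n-m}$, so that
$V_t=\binom nmt^{n-m}V_BV_Y(1+O(t))$. The fiber average of a function
is $\underline a:=V_Y^{-1}f_*(a\,\omega_X^{n-m})$. Set
\[
 \psi_t:=t^{-1}(\underline{\varphi_t}-\varphi_t),\qquad
 \beta_t:=\chi+dd^c\underline{\varphi_t}.
\]
Since $f_*$ commutes with $dd^c$, on $X^\circ$ we have
\begin{equation}\label{eq:beta}
 \beta_t=V_Y^{-1}f_*\bigl((\omega_t-t\omega_X)\wedge\omega_X^{n-m}\bigr),
 \qquad t\,dd^c\psi_t=\beta_t+t\omega_X-\omega_t.
\end{equation}

By Yau's theorem \cite{Yau}, there is a smooth function $\rho$ on
$X^\circ$ with $\underline\rho=0$ such that $\srf:=\omega_X+dd^c\rho$
restricts to $\omega_y$ on each fiber. The logarithm of
$\omega_B^m\wedge\srf^{n-m}/\Omega$ is pluriharmonic, hence constant,
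on each fiber. Integration along the fibers and \eqref{eq:ST} give
\begin{equation}\label{eq:srf}
 \omega_B^m\wedge\srf^{n-m}=V_BV_Ye^{\varphi_B}\Omega.
\end{equation}
Our model metric is
\[
 \nat:=\omega_B+t\srf.
\]
For a large constant $K$, the form $\srf+K\omega_B$ is K\"ahler on
$\overline{X_1}$. Thus $\nat$ is K\"ahler there and uniformly
equivalent to $\hat\omega_t$. By \eqref{eq:srf},
\begin{equation}\label{eq:model-volume}
 \omega_t^n=e^{F_t-\varphi_B+e_t}(\nat)^n,\qquad
 e_t=O(t)\quad\text{in every }C^k(\overline{X_1}).
\end{equation}

\subsection{A relative Green estimate}
We use the uniform estimate of Eyssidieux--Guedj--Zeriahi \cite{EGZ}
and Demailly--Pali \cite{DP}. If $\hat\omega_t+dd^cv$ is K\"ahler, then
\begin{equation}\label{eq:EGZ}
 (\hat\omega_t+dd^cv)^n=V_t\,h\,\Omega,\quad\|h\|_{L^2(\Omega)}\leq K
 \quad\Longrightarrow\quad\osc_Xv\leq C(K).
\end{equation}
The next proposition is the counterpart of \cite[Proposition~4.6]{TZ}.
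Comparisons of this kind on compact manifolds go back to
Guo--Phong--Sturm \cite{GPS}, and versions of
Corollary~\ref{cor:green} are known from \cite{GPSS,GT}.
We include the short proofs.

\begin{proposition}\label{prop:green}
Let $E\subset X$ be open, with $\mu_t(E)\leq\varepsilon_0:=4^{-2n}$,
and let $g\geq0$ be continuous on $X$. If
$w\in C^2(E)\cap C(\overline E)$ satisfies $\Delta w\geq-g$ in $E$
and $w\leq0$ on $\partial E$, then
\[
 \sup_Ew\leq C\|g\mathbf1_E\|_{2n}.
\]
\end{proposition}

\begin{proof}
By homogeneity it suffices to prove $w\leq C$ when
$\|g\mathbf1_E\|_{2n}\leq1/4$. The set $K:=\{w\geq1\}$ is compact in
$E$, and $\|(1+g)^n\mathbf1_K\|_2\leq2^{-n}$. Choose a smooth positive
function of $L^2$ norm at most one that exceeds $(1+g)^n$ on $K$.
Adding a constant in $[0,1]$, we obtain a function $H$ with
\[
 \int_XH\,d\mu_t=1,\qquad\|H\|_2\leq2,\qquad H>(1+g)^n\ \text{ on }K.
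\]
Solve $(\hat\omega_t+dd^cv)^n=H\omega_t^n$ by Yau's theorem.
By \eqref{eq:GJSS} and \eqref{eq:EGZ}, $\osc_X(v-\varphi)\leq C$.
The arithmetic--geometric mean inequality gives
\[
 \Delta(v-\varphi)\geq n(H^{1/n}-1)>g\qquad\text{on }K.
\]
If $K$ is nonempty, the maximum of $w+v-\varphi$ on $K$ is therefore
attained where $w=1$. Hence $w\leq1+\osc_X(v-\varphi)$.
\end{proof}

\begin{corollary}\label{cor:green}
The following hold.
\begin{enumerate}
\item[(i)] If $w\in C^2(X)$ and $\Delta w\geq-g$, with $g\geq0$
continuous, then $\sup_Xw\leq C(\|w\|_1+\|g\|_{2n})$.
\item[(ii)] $\|F\|_\infty\leq C$.
\item[(iii)] $\|e^{s\Delta}a\|_\infty\leq Cs^{-2n}\|a\|_1$ for bounded
$a$ and $0<s\leq1$.
\item[(iv)] Every $d_t$-ball of radius $r\leq1$ has $\mu_t$-measure at
least $cr^{4n}$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), put $b:=\|w\|_1/\varepsilon_0$ and apply the proposition to
$w-b$ on $\{w>b\}$. For (ii), apply (i) to $-F$, using
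$\Delta(-F)\geq-n$ and $\|F\|_1=\int_X|F|e^F\Omega\leq C$.

Every symmetric Markov semigroup satisfies
$\|\Delta e^{s\Delta}a\|_{2n}\leq C_ns^{-1}\|a\|_{2n}$
\cite[Chapter~III]{Stein}. Thus (i) gives
$\|e^{s\Delta}a\|_\infty\leq Cs^{-1}\|a\|_{2n}$. We extrapolate as in
\cite{Coulhon}. Put $M:=\sup_{0<s\leq1}s^{2n}\|e^{s\Delta}a\|_\infty$.
Then
\[
 s^{2n}\|e^{s\Delta}a\|_\infty\leq Cs^{2n-1}\|e^{s\Delta/2}a\|_{2n}
 \leq CM^{1-1/(2n)}\|a\|_1^{1/(2n)},
\]
which proves (iii).

For (iv) we follow \cite{Carron}. Applied to the first Dirichlet
eigenfunction of a smooth domain $E$ with $\mu_t(E)\leq\varepsilon_0$,
the proposition gives $\lambda_1(E)\geq c\mu_t(E)^{-1/(2n)}$.
Fix $p\in X$ and put $\vartheta(r):=r^{-4n}\mu_t\{d_t(p,\cdot)<r\}$.
If $r\leq1$ and $\vartheta(r)\leq\varepsilon_0$, we exhaust this ball
by smooth domains and test with $(r-d_t(p,\cdot))_+$. The result is
\[
 \vartheta(r/2)\leq C\vartheta(r)^{1+1/(2n)}.
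\]
If $\vartheta(r)\leq\min\{\varepsilon_0,C^{-2n}\}$, then
$\vartheta(2^{-j}r)$ is nonincreasing in $j$. This is impossible,
since $\vartheta(r)\to\infty$ as $r\to0$ for a smooth metric in real
dimension $2n$.
\end{proof}

\section{Global estimates for the volume ratio}\label{sec:global}
The estimates of this section hold across the singular fibers.

\begin{proposition}\label{prop:global}
The function $W:=1+S+e^{F/2}|\nabla F|^2$ satisfies
\begin{equation}\label{eq:W}
 W\leq C,\qquad \Delta W\geq c|\Ric|^2-C\qquad\text{on }X.
\end{equation}
\end{proposition}

The second inequality will be used in the following form.

\begin{corollary}\label{cor:gauge}
For each $\varepsilon>0$ there are a constant $C_\varepsilon$ and
smooth functions $\Theta_\varepsilon=\Theta_{\varepsilon,t}$ on $X$
with
\begin{equation}\label{eq:gauge}
 0\leq\Theta_\varepsilon\leq\varepsilon,\qquad
 \Delta\Theta_\varepsilon\geq
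 |\Ric|+|\nabla\Theta_\varepsilon|^2-C_\varepsilon.
\end{equation}
\end{corollary}

\begin{proof}
Choose $\delta>0$, independent of $t$, with
$\delta W\leq\min\{1/2,1-e^{-\varepsilon}\}$, and put
$\Theta_\varepsilon:=-\log(1-\delta W)$. Then
\[
 \Delta\Theta_\varepsilon-|\nabla\Theta_\varepsilon|^2
 =\frac{\delta\Delta W}{1-\delta W}
 \geq c\delta|\Ric|^2-C\geq|\Ric|-C_\varepsilon.\qedhere
\]
\end{proof}

\subsection{\texorpdfstring{$L^p$}{Lp} bound of the trace}
We adapt the integral method of \cite{CC} to the Chern--Lu formula
for $f$. It involves the curvature of $\mathbb P^N$, but not that of
a collapsing reference metric.

\begin{lemma}\label{lem:Lp}
For every $1\leq p<\infty$, we have $\|S\|_p\leq C_p$.
\end{lemma}

\begin{proof}
Put $U:=1+S$ and $h:=e^{-4F}$. By Corollary~\ref{cor:green}(ii),
$C^{-1}\leq h\leq C$. From \eqref{eq:system} and \eqref{eq:CL},
\begin{equation}\label{eq:U-h}
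 \Delta\log U\geq-\frac{\langle dd^cF,\chi\rangle}U-C_0S,\qquad
 \Delta h=h\bigl(16|\nabla F|^2+4S-4m_t\bigr).
\end{equation}
Let $w:=\log U+Ah$, with $A$ to be chosen. Since $\chi$ is closed,
$\chi_{j\bar i,\bar j}=S_{\bar i}$. For every smooth function $\phi$,
integration by parts therefore gives
\[
 \int_X\phi\,\langle dd^cF,\chi\rangle\,d\mu_t
 =-\int_XF_i\bigl(\phi_{\bar j}\chi_{j\bar i}+\phi S_{\bar i}\bigr)d\mu_t.
\]
Take $\phi=e^{pw}/U$. Using $0\leq\chi\leq U\omega_t$ and
$|\nabla\log U|\leq|\nabla w|+4Ah|\nabla F|$, we obtain
\begin{align*}
 \left|\int_Xe^{pw}\frac{\langle dd^cF,\chi\rangle}U\,d\mu_t\right|
 &\leq\int_Xe^{pw}|\nabla F|\bigl(p|\nabla w|+2|\nabla\log U|\bigr)d\mu_t\\
 &\leq\int_Xe^{pw}\bigl((p+2)|\nabla w||\nabla F|
          +8Ah|\nabla F|^2\bigr)d\mu_t.
\end{align*}
Insert this and \eqref{eq:U-h} into
$\int_Xe^{pw}(\Delta w+p|\nabla w|^2)\,d\mu_t=0$. We find
\begin{align*}
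 0\geq{}&\int_Xe^{pw}\bigl(p|\nabla w|^2-(p+2)|\nabla w||\nabla F|
                 +8Ah|\nabla F|^2\bigr)d\mu_t\\
 &+\int_Xe^{pw}\bigl((4Ah-C_0)S-4nAh\bigr)d\mu_t.
\end{align*}
Choose $A=A(p)$ so that $32pAh\geq(p+2)^2$ and $4Ah\geq C_0+1$.
The first integrand is then nonnegative. Since $e^{pw}$ is comparable
to $U^p$, it follows that
$\int_XU^{p+1}d\mu_t\leq C_p\int_XU^p\,d\mu_t$.
H\"older's inequality gives $\|U\|_{p+1}\leq C_p$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:global}}
Put $P:=e^{F/2}|\nabla F|^2$. The product rule gives
\[
 e^{-F/2}\Delta P=\Delta|\nabla F|^2
 +\operatorname{Re}(F_{ij}F_{\bar i}F_{\bar j})+F_{i\bar j}F_{\bar i}F_j
 +\tfrac14|\nabla F|^4+\tfrac12|\nabla F|^2\Delta F.
\]
As observed in \cite{CC}, the term $F_{i\bar j}F_{\bar i}F_j$ cancels
against the Ricci term of \eqref{eq:Bochner}. By \eqref{eq:system},
\begin{align*}
 e^{-F/2}\Delta P={}&\bigl|F_{ij}+\tfrac12F_iF_j\bigr|^2+|F_{i\bar j}|^2
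 -2\langle\nabla S,\nabla F\rangle\\
 &-\chi_{i\bar j}F_{\bar i}F_j+\tfrac12(m_t-S)|\nabla F|^2.
\end{align*}
Since $F$ is bounded and $|\nabla S|^2\leq S|\nabla\partial f|^2$,
Young's inequality yields
\[
 \Delta P\geq2c|F_{i\bar j}|^2-|\nabla\partial f|^2-CSP.
\]
By \eqref{eq:CL},
$\Delta S\geq|\nabla\partial f|^2-S|F_{i\bar j}|-CS^2$.
Adding the two inequalities,
\begin{equation}\label{eq:W-pre}
 \Delta W\geq c|F_{i\bar j}|^2-CSW.
\end{equation}
We have $\|W\|_1\leq C$, because
$\int_X|\nabla F|^2d\mu_t=\int_XF(S-m_t)\,d\mu_t\leq C$.
Corollary~\ref{cor:green}(i) and Lemma~\ref{lem:Lp} now give
\[
 \sup_XW\leq C+C\|S\|_{4n}\|W\|_{4n}
 \leq C+C\bigl(\sup_XW\bigr)^{1-1/(4n)}.
\]
Thus $W\leq C$. The second inequality in \eqref{eq:W} follows from
\eqref{eq:W-pre} and $|\Ric|\leq|F_{i\bar j}|+S$.\qed

\section{\texorpdfstring{$C^0$}{C0} convergence of the metrics}\label{sec:C0}
The goal of this section is the following comparison with the model.

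\begin{proposition}\label{prop:C0}
Locally uniformly on $X^\circ$, we have
\[
 \varphi_t\to\varphi_B,\qquad F_t\to\varphi_B,\qquad
 |\omega_t-\nat|_{\nat}\to0.
\]
\end{proposition}

We first bound the metric, and then identify the limit of the
potentials. The barriers in the first and third subsections are those
of \cite{Tosatti} and \cite{TWY}, corrected by $\Theta_\varepsilon$.

\subsection{Uniform equivalence}
\begin{lemma}\label{lem:C2}
On each compact subset of $X^\circ$, we have $|\psi_t|\leq C$ and
$C^{-1}\hat\omega_t\leq\omega_t\leq C\hat\omega_t$.
\end{lemma}

\begin{proof}
Since $\chi\leq C\omega_t$, on $\overline{X_1}$ we have
\[
 \frac{(\omega_t|_{X_y})^{n-m}}{(\omega_X|_{X_y})^{n-m}}
 =\frac{\chi^m\wedge\omega_t^{n-m}}{\chi^m\wedge\omega_X^{n-m}}
 \leq C\frac{\omega_t^n}\Omega\leq Ct^{n-m}.
\]
On a fiber, $t^{-1}\omega_t=\omega_X-dd^c\psi_t$, and $\psi_t$ has
mean zero. Yau's $C^0$ estimate, applied to this compact family of
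fibers, gives $|\psi_t|\leq C$.

By \eqref{eq:beta}, $\beta_t\geq-Ct\chi$ on $\overline{X_1}$, and
hence $t\Delta\psi_t\geq T-C$. By \eqref{eq:logCL} for $\omega_X$,
$\Delta\log T\geq-|\Ric|-CT/t$. For a large fixed $A$, the function
\[
 w:=\log T+A\psi_t+\Theta_1+2\log(1-|z|^2)
\]
therefore satisfies
\[
 \Delta w\geq t^{-1}(T-C)-C(1-|z|^2)^{-2}\qquad\text{on }X_1.
\]
The last term was estimated using $S\leq C$. At a maximum of $w$ we
get $(1-|z|^2)^2T\leq C$, so $w\leq C$ on $X_1$. Thus
$\tr\hat\omega_t=S+T\leq C$ on $X_{1/2}$. The reverse bound follows
from $\omega_t^n\leq C\hat\omega_t^n$ on this set.
\end{proof}

\subsection{The limit of the potentials}
\begin{lemma}\label{lem:limit}
Both $\varphi_t$ and $F_t$ converge to $\varphi_B$ locally uniformly
on $X^\circ$.
\end{lemma}

\begin{proof}
On compact subsets of $X^\circ$, the functions $\varphi_t$ have
bounded $\omega_X$-Laplacian and fiber oscillation $O(t)$.
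Also $|dF_t|_{\hat\omega_t}\leq C$ there, so the $F_t$ are uniformly
Lipschitz for $\omega_X$ and have fiber oscillation $O(\sqrt t)$.
Any sequence $t\to0$ thus has a subsequence along which
$\varphi_t\to\varphi_0$ and $F_t\to F_0$ locally uniformly, with
$\varphi_0,F_0$ bounded and continuous on $B^\circ$. It suffices to
show that both equal $\varphi_B$.

Put $\tilde\omega_t:=\beta_t+t\omega_X=\omega_t+t\,dd^c\psi_t$.
By \eqref{eq:beta} and Lemma~\ref{lem:C2}, the forms $\beta_t$ are
locally bounded on $B^\circ$. For $\zeta\in C_c^\infty(B^\circ)$ and
$k\in\{0,1\}$, integration by parts gives
\begin{align*}
 &\int_X\zeta\,(t\omega_X)^k\wedge(\tilde\omega_t^{n-k}-\omega_t^{n-k})\\
 &\qquad=t\sum_{j=0}^{n-k-1}\int_X\psi_t\,dd^c\zeta\wedge(t\omega_X)^k
 \wedge\omega_t^j\wedge\tilde\omega_t^{n-k-1-j}=O(t)V_t,
\end{align*}
since each $(1,1)$-form on the right is bounded with respect to
$\hat\omega_t$. Expanding the powers of $\tilde\omega_t$ and using
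$n\binom{n-1}m=(n-m)\binom nm$, we obtain
\begin{equation}\label{eq:pushforward}
 \int_X\zeta\,d\mu_t=\frac1{V_B}\int_B\zeta\beta_t^m+O(t),\qquad
 \int_X\zeta T\,d\mu_t=\frac{n-m}{V_B}\int_B\zeta\beta_t^m+O(t).
\end{equation}
We have $\beta_t\geq-Ct\chi$ locally, and
$\underline{\varphi_t}\to\varphi_0$ locally uniformly. The convergence
theorem of Bedford--Taylor \cite{BT} and the first identity give
\begin{equation}\label{eq:limit-MA}
 \chi+dd^c\varphi_0\geq0,\qquad
 (\chi+dd^c\varphi_0)^m=V_Be^{F_0}f_*\Omega\qquad\text{on }B^\circ.
\end{equation}

Next put $a_t:=F_t-\varphi_t$. By \eqref{eq:system},
\[
 d\nu_t:=\Delta a_t\,d\mu_t=(T-n+m_t)\,d\mu_t.
\]
This signed measure has total mass zero, and $|\nu_t|\leq\nu_t+2n\mu_t$.
By \eqref{eq:pushforward}, $\int_X\zeta\,d\nu_t\to0$ for
$\zeta\in C_c^\infty(B^\circ)$. The total variation is bounded, so the
same holds for continuous $\zeta$ of compact support. If
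$0\leq\zeta\leq1$, it follows that $\int_X\zeta a_t\,d\nu_t\to0$ and
\[
 \int_X(1-\zeta)\,d|\nu_t|\leq o(1)+C\int_X(1-\zeta)\,\Omega.
\]
The last integral is as small as we please for a suitable $\zeta$.
Since $a_t$ is bounded,
\[
 \int_X|\nabla a_t|^2\,d\mu_t=-\int_Xa_t\,d\nu_t\longrightarrow0.
\]
As $\omega_t\leq C\omega_X$ locally and $d\mu_t\geq c\,\Omega$, the
function $F_0-\varphi_0$ is constant. The constant is zero, because
$\int_Xe^{F_0}\Omega=\int_Xe^{\varphi_0}\Omega=1$.

Finally, $\varphi_0$ extends to a bounded $\chi$-plurisubharmonic
function on the normal variety $B$. Neither side of
\eqref{eq:limit-MA} charges $B\setminus B^\circ$. Hence $\varphi_0$
solves \eqref{eq:ST}, and $\varphi_0=\varphi_B$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:C0}}
The following maximum principle will be applied twice.

\begin{lemma}\label{lem:sharp}
Let $q>0$ and $\lambda_t\geq1$. Suppose that $Q_t,h_t$ are smooth on
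$\overline{X_1}$, that $C^{-1}\leq Q_t\leq C$, that $h_t\to0$
uniformly, and that
\[
 \Delta\log Q_t\geq-|\Ric|-C\lambda_t,\qquad
 \Delta h_t\geq\lambda_t\bigl(Q_t-q-o(1)\bigr)
\]
uniformly on $X_1$. Then $Q_t\leq q+o(1)$ uniformly on $X_{1/2}$.
\end{lemma}

\begin{proof}
Fix $\varepsilon\in(0,1)$ and $A>0$, and take $t$ so small that
$A|h_t|\leq\varepsilon$. For $|z_0|\leq1/2$, consider
\[
 w:=\log Q_t+\Theta_\varepsilon+Ah_t-K|z-z_0|^2,\qquad K:=8\log C+16.
\]
The choice of $K$ forces the maximum of $w$ on $\overline{X_1}$ to be
interior. At that point \eqref{eq:gauge} gives
$Q_t\leq q+o(1)+C'_\varepsilon/A$. On the fiber over $z_0$ we
therefore have
\[
 \log Q_t\leq\log\bigl(q+o(1)+C'_\varepsilon/A\bigr)+3\varepsilon.
\]
Let $t\to0$, then $A\to\infty$, and then $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:C0}]
Only the third assertion remains. All limits below are uniform over
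compact subsets of $B^\circ$.

\noindent\textbf{The base directions.}
By \eqref{eq:system}, $\Delta(\varphi_B-F_t)=\tr\omega_B-m_t$.
Lemmas~\ref{lem:C2} and~\ref{lem:limit} and \eqref{eq:logCL} allow us
to apply Lemma~\ref{lem:sharp} with $Q_t=\tr\omega_B$,
$h_t=\varphi_B-F_t$ and $\lambda_t=1$. Thus the nonzero eigenvalues
$\kappa_1,\ldots,\kappa_m$ of $\omega_B$ with respect to $\omega_t$
satisfy
\begin{equation}\label{eq:base-trace}
 \kappa_1+\cdots+\kappa_m\leq m+o(1).
\end{equation}
Their product is $\binom nm\omega_B^m\wedge\omega_t^{n-m}/\omega_t^n$.
By \eqref{eq:srf} and Lemma~\ref{lem:limit},
\[
 J_t:=\frac{(t^{-1}\omega_t|_{X_y})^{n-m}}{\omega_y^{n-m}}
 =(1+o(1))\,\kappa_1\cdots\kappa_m\leq1+o(1).
\]
The mean of $J_t$ with respect to $\omega_y^{n-m}$ is one, so
$J_t\to1$ in $L^1(X_y)$. With \eqref{eq:base-trace}, this shows that
each $\kappa_i\to1$ in measure on $X_y$. Insert
$\omega_t\geq(\max_i\kappa_i)^{-1}\omega_B$ into \eqref{eq:beta} to get
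\begin{equation}\label{eq:beta-lower}
 \beta_t\geq(1-o(1))\,\omega_B.
\end{equation}

\noindent\textbf{The fiber potential.}
Put $h_t:=\psi_t+\rho$, which vanishes if $m=n$. Otherwise
$t^{-1}\omega_t=\omega_y-dd^ch_t$ on $X_y$, and integration by parts
gives
\[
 \int_{X_y}i\partial h_t\wedge\bar\partial h_t\wedge\omega_y^{n-m-1}
 \leq\int_{X_y}h_t(J_t-1)\,\omega_y^{n-m}\longrightarrow0.
\]
Since $\underline{h_t}=0$, we have $h_t\to0$ in $L^2(X_y)$.
Its fiber Laplacian is bounded by Lemma~\ref{lem:C2}, so $h_t\to0$
uniformly.

\noindent\textbf{The full trace.}
Put $Q_t:=\tr\nat$. By \eqref{eq:beta} and \eqref{eq:beta-lower},
\[
 t\Delta h_t=\tr(\beta_t+t\srf)-n\geq Q_t-n-o(1).
\]
Write $\nat=(1-Kt)\omega_B+t(\srf+K\omega_B)$. By \eqref{eq:logCL},
the trace $Q$ of either summand satisfies
$\Delta\log Q\geq-|\Ric|-C/t$. This inequality passes to the sum, by
convexity of $(a,b)\mapsto\log(e^a+e^b)$. Lemma~\ref{lem:sharp} with
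$\lambda_t=1/t$ gives $\tr\nat\leq n+o(1)$. On the other hand,
$(\nat)^n/\omega_t^n\to1$ by \eqref{eq:model-volume}. Hence all
eigenvalues of $\nat$ with respect to $\omega_t$ tend to one.
\end{proof}

\section{Higher order estimates}\label{sec:higher}
Fix a smooth trivialization $\overline{X_1}\simeq\{|z|\leq1\}\times Y$
and a product volume form $d\lambda=dx\,d\lambda_Y$. Let
$\partial_1,\ldots,\partial_{2m}$ be the real coordinate fields of the
ball. Choose finitely many divergence-free vector fields $Y_b$ on
$(Y,d\lambda_Y)$ that span every tangent space. They exist because, in
a volume-preserving chart, any tangent vector is the value of a
compactly supported divergence-free field. We write
\[
 \{P_i\}:=\{\partial_a,\ Y_b\},\qquad
 \{Z_i\}:=\{\partial_a,\ t^{-1/2}Y_b\}.
\]
All these fields are skew-adjoint for $d\lambda$. Let $\|\cdot\|_{k,r}$
be the $H^k(X_r)$ norm defined by $d\lambda$ and the fields $P_i$.
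It does not depend on $t$.

\begin{definition}
The \emph{components} of a differential form are its values on the
fields $Z_i$. A family of functions is \emph{uniformly smooth} if, for
each $k$, its $C^k$ norm in a fixed metric is bounded as $t\to0$.
For a function $w$, we put $Zw:=(Z_iw)_i$ and
\[
 \D w:=\bigl(w,\ \partial_aw,\ \partial_a\partial_{a'}w,\
 t^{-1/2}\partial_aY_bw,\ t^{-1}Y_bw,\ t^{-1}Y_bY_{b'}w\bigr).
\]
\end{definition}

The metric $\hat\omega_t$ is equivalent to $|dx|^2+tg_Y$ for a fixed
metric $g_Y$. Thus the $\hat\omega_t$-norm of a form is comparable to
the size of its components. Set
\[
 v:=\varphi_t-\varphi_B-t\rho,\qquad u:=F_t-\varphi_B,
\]
so that $\omega_t=\nat+dd^cv$. Let $\sigma$ be the array of components
of $dd^cv$. By Propositions~\ref{prop:global} and~\ref{prop:C0},
\begin{equation}\label{eq:input}
 \sup_{X_1}\bigl(|\sigma|+|u|+|v|\bigr)\to0,\qquad\sup_{X_1}|Zu|\leq C.
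\end{equation}

\begin{proposition}\label{prop:higher}
For every $k\geq0$ and $r<1$, the quantity
$\|\D v\|_{k,r}+\|Zu\|_{k,r}$ is bounded as $t\to0$.
\end{proposition}

\subsection{Linear estimates}
We first record how the operators depend on $t$. Let $\mathcal D$
denote the families of operators obtained by combining the entries of
$\D$ with uniformly smooth coefficients. The fields $\partial_a$
commute with all $P_i$, and $[Y_b,Y_{b'}]$ is a combination of the
$Y_{b''}$ with coefficients in $C^\infty(Y)$. Consequently,
\begin{equation}\label{eq:commutators}
 [P_i,\mathcal D]\subset\mathcal D,\qquad
 [P_i,Z_j]=\sum_lc_{ij}^lZ_l=\sum_lZ_l\circ c_{ij}^l,
\end{equation}
with $c_{ij}^l$ smooth and independent of $t$. The last equality
follows from skew-adjointness.

Let $J$ be the complex structure of $X$, and put
$d^cw=-\frac12dw\circ J$. Since $f$ is holomorphic, $JY_b$ is vertical,
and $J\partial_a$ is a constant horizontal field plus a vertical field.
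The formula
\[
 2\,dd^cw(\xi,\xi')=\xi'(J\xi)w-\xi(J\xi')w+(J[\xi,\xi'])w
\]
then shows that every component of $dd^c$ belongs to $\mathcal D$.
It also shows that
\begin{equation}\label{eq:base-laplacian}
 2\sum_{a=1}^mdd^cw(\partial_{2a-1},\partial_{2a})
 =\sum_{a=1}^{2m}\partial_a^2w+O(\sqrt t)\,|\D w|.
\end{equation}

Choose $1$-forms $\eta^b$ on $Y$ with $\sum_b\eta^b\otimes Y_b=\mathrm{id}$.
Every form is expanded by its components in the $1$-forms $dx_a$ and
$\sqrt t\,\eta^b$. Hence a wedge product of top degree equals
$t^{n-m}d\lambda$ times a multilinear expression in the components of
its factors, with smooth coefficients independent of $t$.
In particular, for a K\"ahler form $\gamma$,
\[
 n\,d\zeta\wedge d^cw\wedge\gamma^{n-1}
 =t^{n-m}a^{ij}(\gamma)\,Z_i\zeta\,Z_jw\,d\lambda,
\]
where $a^{ij}(\gamma)$ is a polynomial in the components of $\gamma$
with uniformly smooth coefficients. Repeated indices are summed.
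By Stokes' theorem,
\begin{equation}\label{eq:div-form}
 n\,dd^cw\wedge\gamma^{n-1}
 =t^{n-m}Z_i\bigl(a^{ij}(\gamma)Z_jw\bigr)\,d\lambda.
\end{equation}

\begin{lemma}\label{lem:linear}
Let $R\leq1$. Let $\gamma_t$ be K\"ahler forms on $\overline{X_R}$,
uniformly equivalent to $\hat\omega_t$ and with uniformly smooth
components. For each $k\geq0$, all sufficiently small $t$, and all
$w\in C_c^\infty(X_R)$, the following hold.
\begin{enumerate}
\item[(i)] $\|\D w\|_{k,R}\leq C_k\|\Delta_{\gamma_t}w\|_{k,R}$.
\item[(ii)] If $Z_i(a^{ij}(\gamma_t)Z_jw)=g+Z_i\xi_i$, then
$\|Zw\|_{k,R}\leq C_k(\|g\|_{(k-1)_+,R}+\|\xi\|_{k,R})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit $R$, and write $L:=\Delta_{\gamma_t}\in\mathcal D$ and
$\|\cdot\|:=\|\cdot\|_{0,R}$. Integration by parts gives
$\int|dd^cw|_{\gamma_t}^2\gamma_t^n=\int(Lw)^2\gamma_t^n$. Since
$\gamma_t^n$ is comparable to $t^{n-m}d\lambda$, each component of
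$dd^cw$ has norm at most $C\|Lw\|$.

The vertical components control $t^{-1}$ times the Laplacian of
$w|_{X_y}$ in the metric $\omega_X|_{X_y}$. The elliptic estimate
modulo constants on the compact fibers gives
\[
 t^{-1}\bigl(\|Y_bw\|+\|Y_bY_{b'}w\|\bigr)\leq C\|Lw\|.
\]
On each horizontal slice, $w$ has compact support in a Euclidean ball.
By \eqref{eq:base-laplacian},
\[
 \|w\|+\|\partial_aw\|+\|\partial_a\partial_{a'}w\|
 \leq C\Bigl\|\sum_a\partial_a^2w\Bigr\|\leq C\|Lw\|+C\sqrt t\,\|\D w\|.
\]
For the mixed derivatives, two integrations by parts give
\[
 \|t^{-1/2}\partial_aY_bw\|^2=\int(\partial_a^2w)(t^{-1}Y_b^2w)\,d\lambda.
\]
Altogether $\|\D w\|\leq C\|Lw\|+C\sqrt t\,\|\D w\|$, which proves (i)
for $k=0$. For $k\geq1$, apply the case $k-1$ to each $P_iw$.
By \eqref{eq:commutators},
\[
 \|\D w\|_{k,R}\leq C\|Lw\|_{k,R}+C\|\D w\|_{k-1,R},
\]
and (i) follows by induction.

For $k=0$, assertion (ii) follows by testing the equation with $w$.
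Indeed, $a^{ij}(\gamma_t)Z_iwZ_jw\geq c|Zw|^2$ and $\|w\|\leq C\|Zw\|$.
For $k\geq1$, apply $P_l$ to the equation. Since $P_l$ is $Z_l$ or
$\sqrt t\,Z_l$, \eqref{eq:commutators} gives
\[
 Z_i\bigl(a^{ij}(\gamma_t)Z_jP_lw\bigr)=Z_i\xi_i',
\]
where $\xi'$ is a combination of $g$, $\xi$, $P_l\xi$ and $Zw$ with
uniformly smooth coefficients. The case $k-1$ then yields
\[
 \|Zw\|_{k,R}\leq C\bigl(\|g\|_{k-1,R}+\|\xi\|_{k,R}+\|Zw\|_{k-1,R}\bigr),
\]
and we conclude by induction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:higher}}
Put $L:=\Delta_{\nat}$, $a_0^{ij}:=a^{ij}(\nat)$ and
$a^{ij}:=a^{ij}(\omega_t)$. We expand \eqref{eq:model-volume}, and we
write the equation $\Delta u=m_t-\tr\omega_B$ by means of
\eqref{eq:div-form}. This gives
\begin{equation}\label{eq:nonlinear}
 Lv=e^{u+e_t}-1-N(\sigma),\qquad Z_i(a^{ij}Z_ju)=b(\sigma).
\end{equation}
Here $N$, $b$ and $a^{ij}-a_0^{ij}$ are polynomials in $\sigma$ with
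uniformly smooth coefficients. All terms of $N$ have degree at least
two, and all terms of $a^{ij}-a_0^{ij}$ have degree at least one.

We use Moser's inequalities \cite[Chapter~13, \S3]{Taylor},
\begin{equation}\label{eq:Moser}
 \begin{gathered}
 \|gh\|_{k,s}\leq C\bigl(\sup|g|\,\|h\|_{k,s}+\sup|h|\,\|g\|_{k,s}\bigr),\\
 \|e^g\|_{k,s}\leq C(\sup|g|)\,(1+\|g\|_{k,s}).
 \end{gathered}
\end{equation}
Their constants are uniform for $1/2\leq s\leq1$ and do not involve
$t$. We also use the iteration lemma \cite[Lemma~6.1]{Giusti}. If a
bounded function $\Phi\geq0$ satisfies
$\Phi(r)\leq\frac12\Phi(s)+C(s-r)^{-p}$ for $r_0\leq r<s\leq r_1$, then
$\Phi(r_0)$ is bounded in terms of $C$, $p$ and $r_1-r_0$.

Fix $1/2\leq r_0<r_1<1$. For $r_0\leq r<s\leq r_1$, choose a cutoff
$\zeta=\zeta(z)$ that equals one on $X_r$, has compact support in
$X_s$, and has derivatives of order $j$ bounded by $C(s-r)^{-j}$.
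The commutator $[L,\zeta]v$ is a combination of $v$ and $Zv$ whose
coefficients have $C^k$ norm at most $C(s-r)^{-k-2}$.

We argue by induction on $k$. By \eqref{eq:input}, both $v$ and $Lv$
are bounded, so Caccioppoli's inequality bounds $\|Zv\|_{0,r_1}$.
Lemma~\ref{lem:linear}(i) for $\zeta v$ and \eqref{eq:input} give the
case $k=0$.

Let $k\geq1$, and assume the case $k-1$. The first derivatives
$P_iZ_jv$ are combinations of the entries of $\D v$, so
\begin{equation}\label{eq:induction}
 \|u\|_{k,r_1}+\|v\|_{k,r_1}+\|Zv\|_{k,r_1}
 +\|\sigma\|_{k-1,r_1}+\|Zu\|_{k-1,r_1}\leq C.
\end{equation}
Apply Lemma~\ref{lem:linear}(i) to $\zeta v$ and use
\eqref{eq:nonlinear}. By \eqref{eq:Moser} and \eqref{eq:induction},
all terms are bounded by $C(s-r)^{-k-2}$, except the one in which $k$
derivatives fall on $N(\sigma)$. For that term, \eqref{eq:Moser} gives
$\|N(\sigma)\|_{k,s}\leq C\sup|\sigma|\,\|\sigma\|_{k,s}$. Therefore
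\[
 \|\D v\|_{k,r}\leq C\sup|\sigma|\,\|\D v\|_{k,s}+C(s-r)^{-k-2}.
\]
For small $t$, the first coefficient is at most $1/2$. The iteration
lemma bounds $\|\D v\|_{k,r_0}$. As the radii were arbitrary,
$\|\sigma\|_{k,r}$ is now bounded for every $r<1$.

Next, \eqref{eq:nonlinear} gives
$Z_i(a_0^{ij}Z_j(\zeta u))=g+Z_i\xi_i$, where
\[
 g:=\zeta b(\sigma)+a^{ij}Z_i\zeta\,Z_ju,\qquad
 \xi_i:=\zeta(a_0^{ij}-a^{ij})Z_ju+a_0^{ij}u\,Z_j\zeta.
\]
By \eqref{eq:Moser} and the gradient bound in \eqref{eq:input},
\[
 \|(a_0^{ij}-a^{ij})Z_ju\|_{k,s}
 \leq C\sup|\sigma|\,\|Zu\|_{k,s}+C\|\sigma\|_{k,s}.
\]
The other terms in $\|\xi\|_{k,s}$ and $\|g\|_{k-1,s}$ are controlled
by \eqref{eq:Moser} and \eqref{eq:induction}.
Lemma~\ref{lem:linear}(ii) thus gives
\[
 \|Zu\|_{k,r}\leq C\sup|\sigma|\,\|Zu\|_{k,s}+C(s-r)^{-k-2}.
\]
The iteration lemma completes the induction.\qed

\subsection{Proof of Theorem~\ref{thm:smooth}}
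By Proposition~\ref{prop:higher}, $\sigma$ is bounded in every
$H^k(X_{3/4})$ as $t\to0$, and it tends to zero uniformly.
Interpolation and the Sobolev embedding give $\sigma\to0$ in every
$C^k(\overline{X_{3/4}})$. Since $\nat\to\omega_B$ smoothly, this
proves the first assertion. The vertical components of $\sigma$ are
the values of $t^{-1}\omega_t|_{X_y}-\omega_y$ on the fields $Y_b$,
which proves the second.

For the last assertion, note that $\Ric(\omega_t)+\omega_B=-dd^cu$.
The functions $u$ and $\Delta u=m_t-\tr\omega_B$ tend to zero uniformly
on $X_1$. Caccioppoli's inequality gives $\|Zu\|_{0,3/4}\to0$.
All three are bounded in every $H^k(X_{3/4})$, so they tend to zero in
these norms. The components of $\omega_t$ are now known to be
uniformly smooth. We may therefore apply Lemma~\ref{lem:linear}(i)
with $\gamma_t=\omega_t$ and $w=\zeta u$, for a fixed cutoff $\zeta$.
It gives $\D u\to0$ in every $H^k(X_{1/2})$, and hence
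$|dd^cu|_{\omega_t}\to0$ uniformly on $X_{1/2}$.\qed

\section{Gromov--Hausdorff convergence}\label{sec:GH}
We return to the norms $\|\cdot\|_p$ of $L^p(d\mu_t)$. The main step
is the convergence of distances on the regular part.

\begin{proposition}\label{prop:distance}
We have $d_t(p,q)\to d_B(f(p),f(q))$, locally uniformly on
$X^\circ\times X^\circ$.
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:GH}}
Let $0<\varepsilon\leq1$. Since $d\mu_t\leq C\Omega$, there is a
compact set $K\subset B^\circ$ with
$\mu_t(X\setminus f^{-1}K)<c\varepsilon^{4n}$ for all small $t$, where
$c$ is the constant of Corollary~\ref{cor:green}(iv). Hence $f^{-1}K$
is $\varepsilon$-dense in $(X,d_t)$.

For any $p\in X^\circ$, Proposition~\ref{prop:distance} on the compact
set $\{p\}\times f^{-1}K$ gives $d_B(f(p),K)\leq\varepsilon$. Thus the
completion $\widehat B$ of $(B^\circ,d_B)$ lies within distance
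$\varepsilon$ of $K$. It is therefore totally bounded, and so compact.
By the same proposition, the distortion of the surjection
$f:(f^{-1}K,d_t)\to(K,d_B)$ tends to zero. It follows that
\[
 \limsup_{t\to0}d_{GH}\bigl((X,d_t),\widehat B\bigr)\leq2\varepsilon.
\]
Letting $\varepsilon\to0$ proves the theorem.\qed

\subsection{A gradient estimate for the heat flow}
The next lemma is a form of the Bakry--\'Emery estimate \cite{BE}.
Bounded functions are used in a similar way to compensate for negative
Ricci curvature in the theory of Kato bounds; see \cite{CMT}.

\begin{lemma}\label{lem:BE}
For every $\varepsilon>0$, every Lipschitz function $a$ on $X$, and
every $s>0$,
\[
 |\nabla e^{s\Delta}a|^2\leq
 e^{\varepsilon+C_\varepsilon s}\,e^{s\Delta}|\nabla a|^2.
\]
\end{lemma}

\begin{proof}
By approximation in $W^{1,2}$, we may assume that $a$ is smooth. Put
$w:=e^{s\Delta}a$, $G:=|\nabla w|^2$, $H:=|w_{ij}|^2+|w_{i\bar j}|^2$
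and $\Theta:=\Theta_\varepsilon$. By \eqref{eq:Bochner},
$(\Delta-\partial_s)G\geq H-|\Ric|G$. Since $|\nabla G|^2\leq2GH$, we
have $2|\nabla\Theta||\nabla G|\leq H+2G|\nabla\Theta|^2$. Hence
\eqref{eq:gauge} gives
\[
 (\Delta-\partial_s)(e^\Theta G)
 \geq e^\Theta G\bigl(\Delta\Theta-|\nabla\Theta|^2-|\Ric|\bigr)
 \geq-C_\varepsilon e^\Theta G.
\]
The lemma follows from the maximum principle and
$0\leq\Theta\leq\varepsilon$.
\end{proof}

We also need cutoff functions of small energy.

\begin{lemma}\label{lem:cutoff}
For $\delta>0$ there are Lipschitz functions $0\leq\zeta_\delta\leq1$,
independent of $t$ and compactly supported in $X^\circ$, with
$\|\nabla\zeta_\delta\|_2^2\leq C\delta$. On any given compact subset
of $X^\circ$, they equal one for small $\delta$.
\end{lemma}

\begin{proof}
Choose homogeneous polynomials $Q_j$ of a common degree $d$ whose zero
set in $\mathbb P^N$ is $B\setminus B^\circ$. After scaling,
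$h:=\log(\sum_j|Q_j(w)|^2/|w|^{2d})$ is nonpositive. The function
$h_\delta:=\max\{h\circ f,-2/\delta\}$ is Lipschitz on $X$ and
satisfies $dd^ch_\delta\geq-C\chi$. Thus
\[
 \|\nabla h_\delta\|_2^2
 =-\int_X(h_\delta+2/\delta)\,\Delta h_\delta\,d\mu_t
 \leq\frac{2C}\delta\int_XS\,d\mu_t\leq\frac{2Cn}\delta.
\]
Take $\zeta_\delta:=\min\{1,2+\delta h_\delta\}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:distance}}
Since $\omega_t\leq C\omega_X$ locally on $X^\circ$, the functions
$d_t$ are locally equicontinuous there. It suffices to prove
convergence for fixed $p,q\in X^\circ$. Put $D:=d_B(f(p),f(q))$.

\noindent\textbf{The upper bound.}
Lift a smooth path in $B^\circ$ from $f(p)$ to $f(q)$ to a path
starting at $p$, and continue it to $q$ inside the fiber.
By Proposition~\ref{prop:C0}, its $\omega_t$-length converges to the
$\omega_B$-length of the original path. Thus $\limsup d_t(p,q)\leq D$.

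\noindent\textbf{The lower bound.}
On $X^\circ$ put $\varrho:=\min\{d_B(f(p),f(\cdot)),D\}$.
Fix $\varepsilon\in(0,1)$. Choose neighborhoods $N_p,N_q\Subset X^\circ$
of $p,q$ such that $\varrho\leq\varepsilon$ on $N_p$ and
$\varrho\geq D-\varepsilon$ on $N_q$, and such that both have
$d_t$-diameter at most $\varepsilon$ for all small $t$.
By Corollary~\ref{cor:green}(ii), their $\mu_t$-measures are at least
a constant $c_\varepsilon>0$.

Let $a:=\zeta_\delta\varrho$, where $\delta$ is so small that
$\zeta_\delta=1$ on $N_p\cup N_q$. On the support of $\zeta_\delta$,
Proposition~\ref{prop:C0} gives $\omega_t\geq(1-o(1))\omega_B$, and
hence $|\nabla\varrho|\leq1+o(1)$. For $t$ small in terms of $\delta$
and $\varepsilon$, we obtain
\[
 |\nabla a|^2\leq1+\varepsilon+C_\varepsilon|\nabla\zeta_\delta|^2
 \qquad\text{almost everywhere on }X.
\]
The constants may depend on $D$, but not on $\delta$.
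Put $w:=e^{s\Delta}a$, with $0<s\leq1$.
Lemmas~\ref{lem:BE} and~\ref{lem:cutoff} and
Corollary~\ref{cor:green}(iii) give
\begin{equation}\label{eq:Lip}
 \sup_X|\nabla w|^2\leq e^{\varepsilon+C_\varepsilon s}
 \bigl(1+\varepsilon+C_\varepsilon s^{-2n}\delta\bigr).
\end{equation}
The spectral theorem and $(1-e^{-x})^2\leq x$ give
\begin{equation}\label{eq:L2close}
 \|w-a\|_2^2\leq s\|\nabla a\|_2^2\leq s(2+C_\varepsilon\delta).
\end{equation}

First choose $s$ with $C_\varepsilon s\leq\varepsilon$ and
$3s<c_\varepsilon\varepsilon^2$. Then choose $\delta$ with
$C_\varepsilon s^{-2n}\delta\leq\varepsilon$, and finally take $t$
small. By \eqref{eq:Lip}, $w$ is $e^{2\varepsilon}$-Lipschitz on all of
$(X,d_t)$. By \eqref{eq:L2close}, there are $p'\in N_p$ and $q'\in N_q$
at which $|w-\varrho|\leq\varepsilon$. Therefore
\[
 D-4\varepsilon\leq w(q')-w(p')
 \leq e^{2\varepsilon}\bigl(d_t(p,q)+2\varepsilon\bigr).
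\]
Letting $t\to0$ and then $\varepsilon\to0$ gives
$\liminf d_t(p,q)\geq D$.\qed

\end{document}
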